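\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\br}{\overline}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\SG}{\mathcal S}
\newcommand{\AG}{\mathcal A}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\ar}{ar}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}
\title[The removability threshold of gaskets]{The removability threshold of the Sierpi\'nski and Apollonian gaskets}
\author{Claude}
\date{Autonomous unpublished manuscript}

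\begin{abstract}
We determine exactly which moduli of continuity make the Sierpi\'nski and Apollonian gaskets removable. A homeomorphism of the plane that is conformal off the Sierpi\'nski gasket and has modulus of continuity $o(1/\log\log(1/t))$ is affine, and there is a non-affine one with modulus $O(1/\log\log(1/t))$. For the Apollonian gasket the threshold is $2^{-\log^*(1/t)}$, where $\log^*$ is the iterated logarithm. The thresholds for quasiconformal maps and for continuous $W^{1,2}$ functions are the same. In particular, both gaskets are removable for H\"older continuous maps. The extremal homeomorphisms are assembled directly from Schwarz--Christoffel maps onto three-pointed stars. We also prove that the construction with triangles proposed by Bishop fails to be continuous whenever the initial triangle is not equilateral.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

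\subsection{Background and main results}
In this paper we find how much continuity must be imposed on a map in order that the Sierpi\'nski gasket $\SG$ or the Apollonian gasket $\AG$ be removable for it. Both sets are known to be non-removable. We show that they are so by a very narrow margin, and we compute the margin.

A compact set $K\subset\C$ is \emph{(quasi)conformally removable} if every homeomorphism of $\C$ that is (quasi)conformal in $\C\setminus K$ is (quasi)conformal in $\C$. It is \emph{$W^{1,2}$-removable} if every continuous function on $\C$ that lies in $W^{1,2}(B\setminus K)$, for some open ball $B\supset K$, lies in $W^{1,2}(B)$. A map that violates one of these properties is called \emph{exceptional}. Sets of $\sigma$-finite length are removable \cite{Be}, and so are boundaries of John and H\"older domains \cite{Jo,JS}, while there are non-removable curves of area zero \cite{Kau,Bi}. See \cite{Yo} for a survey.

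Ntalampekos proved that both gaskets are removable for continuous $W^{1,p}$ functions when $p>2$ \cite{NtDetour}. He then showed that every homeomorphic copy of $\SG$ is non-removable for $W^{1,2}$, and that $\SG$ itself is conformally non-removable \cite{NtGasket}. His exceptional homeomorphism factors through a non-planar surface, which is flattened with the Bonk--Kleiner theorem. Very recently, building on a theorem announced by OpenAI \cite[Theorem 5.1]{Op}, he showed that conformal and $W^{1,2}$-removability are equivalent, and he deduced the conformal non-removability of a large class of sets that includes $\AG$ \cite[Theorems 1.5 and 1.9]{NtCNED}.

These non-removability theorems say nothing about the regularity of the exceptional maps. Yet the homeomorphisms to which one wants to apply removability, such as conjugacies and maps arising from welding, often come with a modulus of continuity. This suggests the following refinement. For a continuous map $f$ on $\C$ and a given compact set $K$ we write
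\[
\omega_f(t)=\sup\{|f(x)-f(y)|: x,y\in K,\ |x-y|\le t\}.
\]

\begin{definition}
Let $\omega\colon(0,\infty)\to(0,\infty)$ be non-decreasing with $\omega(0+)=0$. We say that $K$ is \emph{$\omega$-removable} for conformal maps, for quasiconformal maps, or for $W^{1,2}$, if no exceptional map $f$ of that class satisfies $\omega_f(t)=O(\omega(t))$ as $t\to0$.
\end{definition}

Let $T_0=1$ and $T_{n+1}=e^{T_n}$, and let $\log^*x$ be the least $n\ge 0$ with $T_n\ge x$. For $0<t<1/3$ we define
\[
\omega_{\SG}(t)=\frac1{\log\log(1/t)}\qquad\text{and}\qquad \omega_{\AG}(t)=2^{-\log^*(1/t)}.
\]
Our main result is the following.

\begin{theorem}\label{main}
Let $K$ be the Sierpi\'nski gasket or the Apollonian gasket.
\begin{enumerate}[\upshape(i)]
\item Let $f\colon\C\to\C$ be continuous and lie in $W^{1,2}(B\setminus K)$, where $B\supset K$ is an open ball. If $\liminf_{t\to0}\omega_f(t)/\omega_K(t)=0$, then $f\in W^{1,2}(B)$.
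\item There is a non-affine homeomorphism $f$ of $\C$, conformal in $\C\setminus K$, such that $|f(x)-f(y)|\le C\omega_K(|x-y|)$ for all $x,y\in\C$ with $0<|x-y|<1/3$.
\end{enumerate}
\end{theorem}

A homeomorphism that is quasiconformal off $K$ lies in $W^{1,2}(B\setminus K)$. If it lies in $W^{1,2}(B)$, then it is quasiconformal with the same distortion, since $K$ has area zero. Thus we obtain a complete characterization.

\begin{corollary}\label{equivalence}
For $K\in\{\SG,\AG\}$ and every modulus $\omega$, the following are equivalent.
\begin{enumerate}[\upshape(1)]
\item $K$ is $\omega$-removable for conformal maps.
\item $K$ is $\omega$-removable for quasiconformal maps.
\item $K$ is $\omega$-removable for $W^{1,2}$.
\item $\liminf_{t\to0}\omega(t)/\omega_K(t)=0$.
\end{enumerate}
\end{corollary}

In particular, no exceptional map for either gasket is H\"older continuous or has modulus $(\log(1/t))^{-a}$ with $a>0$. For the Apollonian gasket one cannot even have the modulus $1/\log\cdots\log(1/t)$, with any number of logarithms. By contrast, the standard Sierpi\'nski carpet has H\"older continuous exceptional maps, built from the Cantor function.

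Part (ii) of Theorem \ref{main} contains the main theorem of \cite{NtGasket}, and its proof uses no uniformization of metric surfaces. It is a modification of a construction proposed by Bishop \cite[p.~15]{Bi2}, which runs as follows. Map the unbounded complementary component of $\SG$ conformally onto the exterior of a triangle, sending vertices to vertices. This prescribes the images of the vertices of the central complementary triangle. Map that triangle conformally onto the triangle spanned by these three points, and continue in the same way. It was left open in \cite[Section 1.1]{NtGasket} whether the resulting map extends continuously to the plane. We show that it does not.

\begin{theorem}\label{straight}
Let $f\colon\C\to\C$ be continuous and lie in $W^{1,2}(B\setminus\SG)$, where $B\supset\SG$ is an open ball. Suppose that $f$ maps each of the three sides of every complementary component of $\SG$ injectively onto a line segment. Then $f\in W^{1,2}(B)$.

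Consequently, if the initial triangle in Bishop's construction is not equilateral, then the resulting map has no continuous extension across $\SG$.
\end{theorem}

Our construction shows that one bend in each side is enough to remove this obstruction.

We stress that our results concern these two sets. We do not prove a quantitative form of the general equivalence in \cite{NtCNED}, and we leave it as a question.

\begin{question}
Are conditions (1) and (3) of Corollary \ref{equivalence} equivalent for every compact set of area zero and every concave modulus $\omega$?
\end{question}

\subsection{Sketch of the proof of Theorem \ref{main}}
At each stage of its construction a gasket is covered by small triangles. The \emph{jump} of $f$ on such a triangle is the largest difference between the averages of $f$ on its three sides. If squared jumps are always dominated by the nearby Dirichlet energy, then Green's formula shows that $f$ is a Sobolev function. Hence an exceptional $f$ has a triangle on which the ratio $R$ of the squared jump to the energy is very large.

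Two sides of this triangle realize the jump, and we follow the corner between them. There is too little energy to close the jump quickly, so it persists for $m$ steps, where $m$ is about $R$ for $\SG$ and about $e^R$ for $\AG$. Each step leaves behind a triangle with about half of the jump or more, and one of these $m$ triangles has only a fraction $1/m$ of the energy. So the jump is halved, while $R$ is squared or exponentiated. Iterating gives the two lower bounds.

The construction follows the same pattern in reverse. We map each complementary component conformally onto a thin three-pointed star, so that the triangles of the gasket go to convex cells. This is a thickened form of the map of \cite[Section 5]{NtGasket} that collapses triangles to tripods and leaves convex quadrilaterals between them. The new point is the placement of the stars. We put one star at the center of a cell, and we keep the centers of the following stars almost at the same point, until the cell has been cut into thin sectors. This halves the diameter. If the cell has area about $\varepsilon$, then the number of sectors needed is about $1/\varepsilon$ for $\SG$ and about $e^{1/\varepsilon}$ for $\AG$. Thus $1/\varepsilon$ is squared or exponentiated, exactly as $R$ was.

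\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the geometry of the gaskets and an estimate for boundary values. In Section \ref{sec:stars} we construct the stars. Section \ref{sec:continuous}, which is independent of Section \ref{sec:stars}, contains the proofs of Theorem \ref{main}(i) and Theorem \ref{straight}. Theorem \ref{main}(ii) is proved in Section \ref{sec:conformal}. None of the removability theorems quoted above is used in the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We treat the two gaskets together and call them case (S) and case (A). The notation $a\lesssim b$ means that $a\le Cb$ for a universal constant $C$, and $a\simeq b$ means $a\lesssim b\lesssim a$. The unit disk is $\D$. When the indices $j,k,l$ appear together, they are $1,2,3$ in some order. For $n\ge0$ we set
\begin{align*}
h_n&=2^{-n}, & s_n&=\exp(-\exp(2^n)) &&\text{in case (S)},\\
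h_n&=1/(n+1), & s_n&=1/T_n &&\text{in case (A)}.
\end{align*}
In both cases $h_{n+1}\ge h_n/2$, and $\omega_K(s_n)=2^{-n}$ for $n\geq 2$. Also, $\omega_K(t^{1/5})\simeq\omega_K(t)$ for small $t$.

\subsection{Terminology and geometry of the gaskets}
In case (S), let $V$ be an open equilateral triangle of side $1$ with vertices $q_1,q_2,q_3$ in counterclockwise order, let $W$ be its middle triangle, and let $\Phi_j(z)=(z+q_j)/2$.

In case (A), let $V\subset\D$ be the ideal hyperbolic triangle with vertices $q_j=e^{2\pi ij/3}$, and let $W$ be its inscribed disk. Let $\Phi_j$ be the M\"obius map that fixes $q_j$ and takes $V$ onto the component of $V\setminus\br W$ at $q_j$. In a coordinate in which $q_j=\infty$, two sides of $V$ are horizontal rays, $\D$ is the right half-plane, and $\Phi_j(z)=z+1$. One sees from this that the disks $\Phi_j(\D)$ lie in $\D$ and are mutually externally tangent.

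For a word $w=j_1\cdots j_n$ in the letters $1,2,3$, of length $|w|=n$, we set $\Phi_w=\Phi_{j_1}\circ\dots\circ\Phi_{j_n}$, $V_w=\Phi_w(V)$, and $W_w=\Phi_w(W)$. We call $V_w$ a \emph{triangle of level $n$}. We write $j^i$ for the letter $j$ repeated $i$ times. Two words are \emph{incomparable} if neither extends the other. Define
\[
K_0=\bigcap_{n\ge0}\bigcup_{|w|=n}\br V_w.
\]
It is well known that $K_0$ has area zero and that $\max_{|w|=n}\diam V_w\to0$. In case (S) we have $K_0=\SG$. In case (A) we have $\AG=K_0\cup\{1/z:z\in K_0\}$. Every Apollonian gasket is a M\"obius image of this one.

The vertices of $V_w$ are $q_j(w)=\Phi_w(q_j)$, and $\sigma_j(w)$ is the \emph{side} opposite to $q_j(w)$. The set $\br W_w$ touches $\sigma_j(w)$ at one point $m_j(w)$, its \emph{midpoint}. For $k\ne j$, the side $\sigma_k(wj)$ is the half of $\sigma_k(w)$ between $q_j(w)$ and $m_k(w)$. The side $\sigma_j(wj)$ is the arc of $\partial W_w$ between $m_k(w)$ and $m_l(w)$. Moreover, $q_j(wj)=q_j(w)$ and $q_k(wj)=m_l(w)$. The sides of $V$ and the sides of the form $\sigma_j(wj)$ are called \emph{full}. Every side lies in a unique full side.

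Each side has a \emph{natural parametrization} by $[0,1]$, unique up to direction. It is the affine map in case (S), and the M\"obius map in case (A), that sends $0$ and $1$ to the endpoints and $1/2$ to the midpoint. Let $k\ne j$ and parametrize $\sigma_k(w)$ starting from $q_j(w)$. Then $\sigma_k(wj^i)$ corresponds to $[0,h_i]$, and its own natural parametrization corresponds to
\begin{equation}\label{reparam}
x\mapsto2^{-i}x\quad\text{in case (S)},\qquad x\mapsto \frac{x}{1+ix}\quad\text{in case (A)}.
\end{equation}
Here $i$ is a non-negative integer. Thus the sides contained in a given side correspond to the dyadic intervals in case (S). In case (A) they correspond to the Farey intervals, obtained from $[0/1,1/1]$ by repeated insertion of mediants. A Farey interval whose endpoints have denominators $r,r'$ has length $1/(rr')$.

\begin{lemma}\label{geometry}
The following hold in both cases.
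\begin{enumerate}[\upshape(G1)]
\item If $w$ ends with two distinct letters, then $|\Phi_w'|\simeq\diam V_w$ on $\br V$.
\item $\diam V_{wj^i}\lesssim h_i$ for all $w$, $j$, and $i$.
\item Two triangles of level $n$ with disjoint closures have distance at least $e^{-Cn}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Case (S) is elementary, so consider case (A). For $l\ne j$ the set $\br V_{lj}$ is a compact subset of $\D$, and every $\Phi_v$ maps $\D$ into itself. Thus (G1) follows from Koebe's distortion theorem. For (G2), write $wj^i$ as $j^I$ or as $vlj^I$, where $l\ne j$ and $I\ge i\ge 1$. We have $\diam V_{j^I}\lesssim h_I$, and the maps $\Phi_v$ are uniformly Lipschitz on $\br V_{lj}$.

For (G3), choose $\Lambda$ so that each $\Phi_j$ is $\Lambda$-bi-Lipschitz on $\br\D$. After removing the common prefix of the two words, we may assume that the triangles lie in $V_j$ and $V_l$ with $j\ne l$. One of them, say the first, does not have the common vertex $q$ of $V_j$ and $V_l$ as a vertex. Its word then begins with $jl^ia$, where $a\ne l$, so its points $x$ satisfy $|x-q|\gtrsim\Lambda^{-n}$. Finally, $|x-y|\gtrsim|x-q|^2$ for $y\in V_l$, because the disks $\Phi_j(\D)$ and $\Phi_l(\D)$ are externally tangent at $q$.
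\end{proof}

\subsection{Averages of boundary values}
For a continuous function $F\colon[0,1]\to\C$ we set
\[
[F]^2=\int_0^1\!\!\int_0^1\frac{|F(x)-F(y)|^2}{|x-y|^2}\,dx\,dy.
\]
The next estimate is standard, and we include its short proof.

\begin{lemma}\label{log}
Let $\rho$ be a probability density on $[0,1]$ with $\rho\le L$, where $L\ge2$, and let $a=\int_0^1F$. Then $\int_0^1|F-a|\rho\lesssim[F]\sqrt{\log L}$.
\end{lemma}

\begin{proof}
For a dyadic interval $I$ with halves $I^\pm$, let $d_I$ be the absolute difference of the averages of $F$ on $I^+$ and $I^-$. The sets $I^+\times I^-$ do not overlap, so $\sum_Id_I^2\le4[F]^2$. Write $F-a=\sum_{n\ge0}F_n$, where $F_n$ is the dyadic martingale difference that has modulus $d_I/2$ on each $I$ of length $2^{-n}$. Then $\sum_n\|F_n\|_\infty^2\le[F]^2$ and $\|F_n\|_2\le2^{-n/2}[F]$. With $N=\lceil\log_2L\rceil$ we obtain
\[
\int_0^1|F-a|\rho\le\sum_{n<N}\|F_n\|_\infty+\sqrt L\sum_{n\ge N}\|F_n\|_2\lesssim\sqrt N\,[F].\qedhere
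\]
\end{proof}

\section{Stars}\label{sec:stars}

We construct a conformal map from $W$ onto a hexagon with three prescribed sharp vertices and a core of prescribed position $c$ and size $t$. We call it a \emph{star map}. The estimates must be uniform even when the three vertices are almost collinear.

\begin{prop}\label{star}
There is a universal constant $M$ with the following property. Let $\Delta$ be an open triangle of diameter at most $1$, with vertices $p_1,p_2,p_3$ in counterclockwise order, and suppose that $\br B(c,Mt)\subset\Delta$. Then there is a homeomorphism $G$ from $\br W$ onto a closed hexagon, conformal in $W$, such that:
\begin{enumerate}[\upshape(S1)]
\item The vertices of the hexagon are $p_j=G(m_j(\emptyset))$ and $z_j=G(m_j(j))$, $j=1,2,3$.
\item If $F$ is the composition of $G$ with a natural parametrization of $\sigma_j(j)$, in either direction, then $F([1/4,3/4])\subset\br B(c,Mt)$.
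\item For each such $F$ there is an exponent $\alpha\in[t/6,1]$ such that
\[
|F'(x)|\lesssim tx^{\alpha-1}\quad\text{and}\quad|F(x)-F(0)|\simeq\frac t\alpha\,x^\alpha\qquad\text{for }0<x\le1/2.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\zeta_k=e^{2\pi ik/3}$ and $\ell_k=|p_k-c|\ge Mt$. We work with parameters in the compact convex set
\[
P=\Big\{(v_k,\theta_k)_{k=1}^3\in(\C\times\R)^3:\ |v_k-(p_k-c)|\le Lt,\ \ \frac t{6\ell_k}\le\theta_k\le\frac{4t}{\ell_k}\Big\}.
\]
The universal constant $L$ is specified below, and $M$ is taken large in terms of $L$.

\textbf{The angles.} The triangle with vertices $c,p_k,p_l$ has angle at least $Mt/\ell_k$ at $p_k$. The directions of $v_k$ and $p_k-c$ differ by at most $2Lt/\ell_k$. Hence the angles $\varphi_j$ between $v_k$ and $v_l$ have sum $2\pi$ and satisfy
$\varphi_j\le\pi-(M-2L)(t/\ell_k+t/\ell_l)$. For large $M$ it follows that
\[
b_j:=1-\frac{\varphi_j}\pi-\frac{\theta_k+\theta_l}2>0,\qquad\text{and}\qquad\sum_jb_j+\sum_k\theta_k=1.
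\]
For a complex number $\lambda$ with $|\lambda|=t$, define $g$ on $\br\D$ by $g(0)=c$ and
\[
g'(z)=\lambda\prod_k(1-z/\zeta_k)^{\theta_k-1}\prod_j(1+z/\zeta_j)^{b_j}.
\]
The exponents have sum $-2$, so this is a Schwarz--Christoffel integral. It maps $\partial\D$ onto a closed polygonal curve with angle $\pi\theta_k$ at $g(\zeta_k)$ and angle $\pi(1+b_j)$ at $g(-\zeta_j)$.

This curve is simple. Indeed, it consists of three broken lines, each with two edges, and any two of them start from a common point $g(\zeta_k)$. They leave this point on opposite sides of the angle bisector, at the angle $\pi\theta_k/2$, and then turn away from the bisector by $\pi b_j$ and $\pi b_l$, respectively. Since $\theta_k/2+b_j<1$ and $\theta_k/2+b_l<1$, they stay on opposite sides of the bisecting line. By the argument principle, $g$ is a conformal map onto a hexagon.

\textbf{The vertices.} Write $\zeta_kg'(r\zeta_k)=(1-r)^{\theta_k-1}H_k(r)$ for $0\le r<1$. Since all $\theta_k$ and $b_j$ lie in $(0,1)$, we have $|H_k'|\le Lt$ on $[0,1]$ for a universal $L$, which we now fix. Therefore
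\[
g(\zeta_k)=c+\frac{H_k(1)}{\theta_k}+R_k,\qquad|R_k|\le Lt.
\]
A direct computation gives $t/3\le|H_k(1)|\le2t$ and, with indices modulo $3$,
\[
\arg H_k(1)=\arg\lambda+\frac{2\pi k}3+\frac\pi6(\theta_{k+1}-\theta_{k-1})-\frac\pi3(b_{k+1}-b_{k-1}).
\]
Using $\sum b_j+\sum\theta_k=1$, we find $\arg H_{k+1}(1)-\arg H_k(1)=\varphi_{k+2}$. So there is a unique choice of $\lambda$, continuous on $P$, for which $H_k(1)$ has the direction of $v_k$ for every $k$. With this choice, and since $\ell_k/2\le|v_k|\le2\ell_k$, the formula
\[
(v_k,\theta_k)_k\mapsto\big(p_k-c-R_k,\ |H_k(1)|/|v_k|\big)_k
\]
defines a continuous map of $P$ into itself. By Brouwer's theorem it has a fixed point. There $H_k(1)/\theta_k=v_k$, and so $g(\zeta_k)=p_k$.

\textbf{The estimates.} Let $\psi\colon W\to\D$ be the conformal map with $\psi(m_k(\emptyset))=\zeta_k$, and set $G=g\circ\psi$. By symmetry $\psi(m_j(j))=-\zeta_j$, which gives (S1). Write $F=g\circ\gamma$, where $\gamma(0)=\zeta_k$. The arc $\gamma([1/4,3/4])$ has a fixed positive distance from $\zeta_1,\zeta_2,\zeta_3$. Integrating $g'$ along radii gives $|g-c|\lesssim t$ there, with a constant independent of $M$. This is (S2), if $M$ is large.

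For $0<x\le1/2$ we have $|\gamma(x)-\zeta_k|\simeq x^\nu$ and $|\gamma'(x)|\simeq x^{\nu-1}$, where $\nu=3$ in case (S) and $\nu=1$ in case (A). Let $\alpha=\nu\theta_k\in[t/6,12/M]$. Then $|F'(x)|\lesssim tx^{\alpha-1}$ on $(0,1/2]$, and $|F'(x)|\simeq tx^{\alpha-1}$ on $(0,1/4]$. Since $F$ maps $[0,1/2]$ injectively onto a segment, (S3) follows by integration.
\end{proof}

\section{The continuous case}\label{sec:continuous}

Throughout this section $K\in\{\SG,\AG\}$, and $f\colon\C\to\C$ is continuous and lies in $W^{1,2}(B\setminus K)$. Multiplying by a smooth function that equals $1$ near $K$, we may assume that $f$ has compact support in $B$.

\subsection{Jumps and energies}
For a side $\sigma$, let $F$ be the composition of $f$ with its natural parametrization, and set $a(\sigma)=\int_0^1F$ and $e(\sigma)=[F]^2$. We write $a_j(w)=a(\sigma_j(w))$ and define the \emph{jump} and the \emph{energy} of a word $w$ by
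\[
J(w)=\max_{j,k}|a_j(w)-a_k(w)|,\qquad E(w)=\sum_{j}e(\sigma_j(w))+\int_{V_w\setminus K}|\nabla f|^2.
\]
Note that $J(w)\le\omega_f(\diam V_w)$. The trace theorem on the fixed Lipschitz domain $W$ and the conformal invariance of the Dirichlet integral give
\begin{equation}\label{trace}
\sum_je(\sigma_j(wj))+\max_{j,k}|a_j(wj)-a_k(wk)|^2\lesssim\int_{W_w}|\nabla f|^2\le E(w).
\end{equation}
The trace theorem, applied outside $V$, also shows that $E(\emptyset)<\infty$.

The measure $|x-y|^{-2}dx\,dy$ is M\"obius invariant. Hence the sum of $e(\sigma')$ over non-overlapping sides $\sigma'\subset\sigma$ is at most $e(\sigma)$. Together with \eqref{trace}, this gives
\begin{equation}\label{additive}
\sum_iE(u_i)\lesssim E(w)\quad\text{if the words $u_i$ extend $w$ and are pairwise incomparable.}
\end{equation}
Finally, the maps \eqref{reparam} push Lebesgue measure forward to a density bounded by $h_i^{-2}$. By Lemma \ref{log},
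\begin{equation}\label{drift}
|a_k(wj^i)-a_k(w)|\lesssim\sqrt{E(w)\log(1/h_i)}\qquad\text{for }k\ne j\text{ and }i\ge1.
\end{equation}

\subsection{A criterion for membership in \texorpdfstring{$W^{1,2}$}{W1,2}}
We say that $f$ \emph{satisfies Green's formula on $V$} if
\[
\int_{V\setminus K}(df\wedge\xi+f\,d\xi)=\int_{\partial V}f\xi
\]
for every $1$-form $\xi$ that is smooth near $\br V$.

\begin{lemma}\label{green}
If there is $R\geq 1$ such that $J(w)^2\le R\,E(w)$ for all $w$, then $f$ satisfies Green's formula on $V$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $f$, $\xi$, and $R$. Fix $r,n\ge1$. Replace each word $w$ of length $r$, with last letter $j$, by the word $wj^n$ and the words $wj^ik$, where $0\le i<n$ and $k\ne j$. Let $\mathcal F$ be the resulting family. Up to their boundaries, the triangles $V_u$, $u\in\mathcal F$, and finitely many sets $W_v$ partition $V$, and all $W_v$ with $|v|<r$ occur. Green's formula holds on each $W_v$. Summing over these sets, we obtain
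\[
\sum_v\int_{W_v}(df\wedge\xi+f\,d\xi)=\int_{\partial V}f\xi-\sum_{u\in\mathcal F}\int_{\partial V_u}f\xi.
\]
It suffices to show that the last sum tends to $0$ as first $n\to\infty$ and then $r\to\infty$.

By (G2), the words $wj^n$ contribute at most $C3^rh_n$. Every other $u\in\mathcal F$ ends with two distinct letters. By (G1) and Lemma \ref{log},
\[
\int_{\partial V_u}|f-a_1(u)|\,ds\lesssim\big(J(u)+\sqrt{E(u)}\big)\diam V_u\lesssim\sqrt{E(u)\area(V_u)}.
\]
Also, $|\int_{\partial V_u}a_1(u)\xi|\lesssim\area(V_u)$. Let $A_r$ be the total area of the triangles of level $r$. By \eqref{additive} and the Cauchy--Schwarz inequality, these words contribute at most $C\sqrt{E(\emptyset)A_r}+CA_r$. Since $A_r\to0$, the proof is complete.
\end{proof}

In case (S), Green's formula on $V$ and on $\C\setminus\br V$ together say that the distributional gradient of $f$ is its pointwise gradient, so $f\in W^{1,2}(B)$. In case (A), the sphere is divided into $V$, its image under $1/z$, and three complementary disks of $\AG$. So $f\in W^{1,2}(B)$ provided that both $f(z)$ and $f(1/z)$ satisfy Green's formula on $V$.

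\subsection{Propagation of jumps}
The next lemma is the main step in the lower bound.

\begin{lemma}\label{cascade}
There is a universal constant $C_1\ge1$ with the following property. Suppose that $J(w)>0$ and $J(w)^2\ge R\,E(w)$. Let $\eta>0$, and let $m\ge1$ be an integer with $\log(1/h_m)\le\eta^2R$. Then there are a letter $j$ and a word $w'$ such that
\[
J(wj^m)\ge(1-C_1\eta)J(w),\qquad J(w')\ge\frac{1-C_1\eta}2J(w),\qquad E(w')\le\frac{C_1}mE(w).
\]
\end{lemma}

\begin{proof}
Write $J=J(w)$, choose $j$ so that $|a_k(w)-a_l(w)|=J$, and set $u_i=wj^i$. The assumptions give $\sqrt{E(w)\log(1/h_m)}\le\eta J$. By \eqref{drift},
\[
|a_k(u_i)-a_l(u_i)|\ge(1-C\eta)J\qquad\text{for }0\le i\le m,
\]
which proves the first inequality.

Let $0\le i<m$. By \eqref{additive} we have $\sqrt{E(u_i)}\lesssim\eta J$. Hence, by \eqref{drift} and \eqref{trace}, each of the differences
\[
a_k(u_il)-a_k(u_i),\qquad a_l(u_ik)-a_l(u_i),\qquad a_l(u_il)-a_k(u_ik)
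\]
has modulus at most $C\eta J$. It follows that
\[
J(u_il)+J(u_ik)\ge|a_k(u_il)-a_l(u_il)|+|a_k(u_ik)-a_l(u_ik)|\ge(1-C\eta)J.
\]
For each $i$ keep the one of $u_ik$ and $u_il$ that has the larger jump. These $m$ words are pairwise incomparable. Let $w'$ be the one of least energy, and apply \eqref{additive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
We show that if Green's formula fails on $V$, then $\omega_f(t)\ge c\,\omega_K(t)$ for some $c>0$ and all small $t$. This suffices. Indeed, in case (A) we can also apply it to $f(1/z)$, whose modulus on $\AG$ is at most $\omega_f(Ct)$.

Let $R_0$ be a large constant. By Lemma \ref{green} there is a word $w_0$ with $J(w_0)^2>R_0E(w_0)$. Set $\eta_n=2^{-n-2}/C_1$. Given $w_n$ and $R_n$ with $J(w_n)^2\ge R_nE(w_n)$, let $x_n=\eta_n^2R_n$, and let $m_n$ be the largest integer with $\log(1/h_{m_n})\le x_n$. Lemma \ref{cascade} provides a letter $j_n$ and a word $w_{n+1}$. Since $J(w_{n+1})\ge J(w_n)/4$, we may take $R_{n+1}=m_nR_n/(16C_1)$, so that
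\[
x_{n+1}=\frac{m_nx_n}{64C_1}.
\]
For large $x_n$ we have $m_n\ge x_n$ in case (S) and $m_n\ge e^{x_n}-2$ in case (A). Thus, if $R_0$ is large, the process continues forever, and
\[
\frac{x_n}{64C_1}\ge\Big(\frac{x_0}{64C_1}\Big)^{2^n}\quad\text{in case (S)},\qquad x_{n+1}\ge e^{x_n}\quad\text{in case (A)}.
\]
By (G2) and the maximality of $m_n$, the triangle of the word $w_nj_n^{m_n}$ has diameter at most $Ce^{-x_n}$. If $R_0$ is large, this is at most $s_n$ for every $n$. Since $\prod_n(1-C_1\eta_n)\ge1/2$, we obtain
\[
\omega_f(s_n)\ge J(w_nj_n^{m_n})\ge2^{-n-1}J(w_0).
\]
For $s_{n+1}\le t\le s_n$ and $n\geq 2$ this gives $\omega_f(t)\ge\frac14J(w_0)\,\omega_K(t)$.
\end{proof}

\subsection{Maps with straight sides}
When all sides stay straight, jumps propagate without being halved, and this is incompatible with continuity.

\begin{proof}[Proof of Theorem \ref{straight}]
We first claim that
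\begin{equation}\label{inherit}
\text{each $a_k(wj)$ lies within $C\sqrt{E(w)}$ of one of $a_1(w),a_2(w),a_3(w)$,}
\end{equation}
where we allow $k=j$. For $k\ne j$ this is \eqref{drift}, so consider the three points $a_j(wj)$. They lie on the three sides of the triangle $f(\partial W_w)$, and by \eqref{trace} they are within $C\sqrt{E(w)}$ of each other. This triangle has an angle of at least $\pi/3$, say at $f(m_i(w))$. Two points on the sides of such an angle are at distance at most $2/\sqrt3$ times their mutual distance from the vertex. Hence all three points are within $C\sqrt{E(w)}$ of $f(m_i(w))$. Next, $f$ maps $\sigma_i(w)$ monotonically onto a segment, so $f(m_i(w))$ lies between the averages of $f$ on the two halves of $\sigma_i(w)$. By \eqref{drift} it is within $C\sqrt{E(w)}$ of $a_i(w)$. This proves \eqref{inherit}.

Suppose that $f\notin W^{1,2}(B)$. By Lemma \ref{green}, for any large $R$ there is $w_0$ with $J(w_0)^2>R\,E(w_0)$. Let $g=J(w_0)/4$. Project the three points $a_j(w_0)$ to the line through the two farthest ones. The projections leave a gap of length at least $2g$. So there is a $1$-Lipschitz affine function $\ell\colon\C\to\R$ such that the numbers $\ell(a_j(w_0))$ have modulus at least $g$ and take both signs. We call a word $w$ \emph{split} if the numbers $\ell(a_j(w))$ have modulus at least $g/2$ and take both signs.

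Fix a universal integer $m$ that is at least four times the constant in \eqref{additive}. We construct split words $w_n$ with $E(w_n)\le4^{-n}E(w_0)$, where $w_{n+1}$ extends $w_n$ by at least one and at most $m$ letters. Suppose that $w_0,\dots,w_n$ are given, and let $u$ extend $w_n$ by at most $m$ letters. By \eqref{inherit} and \eqref{additive}, each $a_j(u)$ is within
\[
Cm\sum_{i\le n}\sqrt{E(w_i)}\le2Cm\sqrt{E(w_0)}
\]
of one of the averages of $w_0$. For large $R$ this is less than $g/2$, so $|\ell(a_j(u))|\ge g/2$. Likewise, for large $R$, any two averages of such words that are compared in \eqref{trace}, or in \eqref{drift} with $i=1$, differ by less than $g$, so $\ell$ has the same sign at both.

Choose $j$ so that $\ell$ has opposite signs at $a_k(w_n)$ and $a_l(w_n)$, and let $u_i=w_nj^i$ for $0\le i<m$. Then $\ell$ has opposite signs at $a_k(u_il)$ and $a_l(u_ik)$, and it has the same sign at $a_l(u_il)$ and $a_k(u_ik)$. So one of $u_ik$ and $u_il$ is split. By \eqref{additive}, one of these $m$ split words has energy at most $E(w_n)/4$, and we take it as $w_{n+1}$.

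Now $J(w_n)\ge g$ for all $n$, while $\diam V_{w_n}\to0$. This contradicts the continuity of $f$ and proves the first assertion.

Finally, suppose that Bishop's map extends continuously across $\SG$. The complementary components have disjoint images, so the Dirichlet integral is finite near $\br V$. By the first assertion, applied after a cut-off, and by Weyl's lemma, the map is holomorphic near $\br V$. At each vertex of $V$ it is injective on a sector of angle $5\pi/3$, so its derivative there is non-zero and it preserves that angle. Hence the initial triangle is equilateral.
\end{proof}

\section{Conformal non-removability}\label{sec:conformal}

In this section we prove Theorem \ref{main}(ii). The map $f$ will be conformal off $K_0\subset K$.

\subsection{Cells}
Let $Q_\emptyset$ be an open equilateral triangle of side $1$. In case (S), take $Q_\emptyset=V$ and let $f$ be the identity outside $V$. In case (A), let $f$ be the conformal map from the exterior of $V$ onto the exterior of $Q_\emptyset$ that fixes $\infty$ and sends vertices to vertices, which exists by symmetry. At each vertex it changes the exterior angle from $2\pi$ to $5\pi/3$. Hence, if $F$ is the composition of $f$ with a natural parametrization of a side of $V$, then
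\begin{equation}\label{outer}
|F'(x)|\simeq\min\{x,1-x\}^{\alpha-1},
\end{equation}
with $\alpha=1$ in case (S) and $\alpha=5/6$ in case (A); see \cite[Theorem 3.9]{Po} for the behavior of conformal maps at corners.

Suppose that $f$ has been defined on $\partial V_w$ as an orientation-preserving homeomorphism onto the boundary of an open convex polygon $Q_w\subset Q_\emptyset$, called the \emph{cell} of $w$. Let $p_j(w)=f(m_j(w))$, and let $\Delta_w\subset Q_w$ be the open triangle with these vertices. We will choose a point $c_w$ and a number $t>0$ with $\br B(c_w,Mt)\subset\Delta_w$, take the star map $G$ of Proposition \ref{star}, and define
\[
f=G\circ\Phi_w^{-1}\quad\text{on }\br W_w.
\]
The \emph{inner vertices} $z_j(w)=p_j(wj)$ of this star lie in $\Delta_w$. The curve $f(\partial V_{wj})$ bounds the intersection of $Q_w$ with the convex sector that has vertex $z_j(w)$ and sides through $p_k(w)$ and $p_l(w)$. This intersection is the cell $Q_{wj}$, and it is again convex. Thus the star and the three new cells divide $Q_w$ in the same way as $W_w$ and the triangles $V_{wj}$ divide $V_w$. Each half of a side is mapped onto a segment, so the vertices of $Q_w$ are among the points $f(q_j(w))$ and $p_j(w)$.

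At each vertex of each triangle $V_w$ we declare that exactly one of the two sides has a \emph{tip}. For $w=\emptyset$, the side $\sigma_j(\emptyset)$ has a tip at $q_{j+1}$, with indices modulo $3$. In $V_{wj}$, the full side $\sigma_j(wj)$ has tips at both of its ends, and at $q_j(w)$ the tip is inherited from $V_w$.

Write $w=vj^I$, where $v$ is empty or does not end with $j$. The side of $V_w$ with a tip at $q_j(w)$ lies in a full side of $V_v$. In the natural parameter of that full side, starting at $q_j(w)$, it is the interval $[0,h_I]$. Let $F$ be $f$ in this parameter. By (S3) or \eqref{outer},
\begin{equation}\label{tip}
\frac{|F(x)-F(0)|}{|F(y)-F(0)|}\simeq\Big(\frac xy\Big)^\alpha\qquad\text{for }x,y\in(0,1/2].
\end{equation}
We call $\alpha$ the \emph{exponent} of the tip, and we set
\[
\lambda_j(w)=\frac{|F(h_{I+3})-F(0)|}{|F(h_{I+2})-F(0)|}\gtrsim1.
\]

The \emph{trimmed side} $\sigma^\circ$ is obtained from a side $\sigma$ by removing, at each of its tips, the part with parameter in $[0,h_2)$, in the natural parameter of $\sigma$ starting at that tip. Let $X_j(w)=f(\sigma_j(w)^\circ)$. This set contains $p_j(w)$, and it contains $p_j(wk)$ for $k\ne j$. Each point $f(q_j(w))$ lies in one of the three sets. We measure the thickness of a cell by
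\[
\ar(w)=\min\{\area(x_1,x_2,x_3):x_j\in X_j(w)\},
\]
where $\area(x_1,x_2,x_3)$ is the area of the triangle with these vertices. The sets $X_j(\emptyset)$ are disjoint and no side of $Q_\emptyset$ meets all three, so $\ar(\emptyset)>0$.

\begin{lemma}\label{area}
Suppose that every point of $X_j(wj)$ lies in $\Delta_w$ and has $j$-th barycentric coordinate at least $\mu$. Then $\ar(wj)\ge\lambda_j(w)\,\mu\,\ar(w)$.
\end{lemma}

\begin{proof}
Let $\sigma_l(w)$ be the side with a tip at $q_j(w)$, and set $q=f(q_j(w))$ and $p_i=p_i(w)$. Denote by $[\cdot,\cdot,\cdot]$ the signed area, with the sign chosen so that $[p_j,p_k,p_l]>0$. It is affine in each variable. It is non-negative on triples that lie in the corresponding cyclic order on the boundary of a convex set.

Take $y\in X_j(wj)$, $x_k\in X_k(wj)$, and $x_l\in X_l(wj)$. Then $x_k\in X_k(w)$. Since $f(\sigma_l(wj))$ is a segment ending at $q$, we can write $x_l=(1-s)q+sx$, where $\lambda_j(w)\le s\le1$ and $x\in X_l(w)\cap f(\sigma_l(wj))$. The convexity of $Q_{wj}$ gives $[y,x_k,q]\ge0$, so
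\[
[y,x_k,x_l]\ge s\,[y,x_k,x].
\]
The points $p_j,p_k,x_k,q,x,p_l$ lie in this cyclic order on $\partial Q_w$. Hence $[p_k,x_k,x]\ge0$, $[p_l,x_k,x]\ge0$, and $[p_j,x_k,x]\ge\ar(w)$. Expanding $y$ in barycentric coordinates, we obtain $[y,x_k,x]\ge\mu\ar(w)$.
\end{proof}

\subsection{Inductive choice of the stars}
Fix a universal $\kappa\in(0,1/8]$ so small that the left side of \eqref{tip} is at most $1/2$ whenever $(x/y)^\alpha\le2\kappa$. For a word $u$ and a letter $j$, let $I$ and $\alpha$ belong to the tip of $V_u$ at $q_j(u)$, as above. Define $N=N(u,j)$ as the least integer with $(h_{I+N}/h_I)^\alpha\le\kappa$. Since $h_{n+1}\ge h_n/2$ and $\alpha\le1$, we have $N\ge3$ and
\begin{equation}\label{N}
\kappa/2\le(h_{I+N}/h_I)^\alpha\le\kappa.
\end{equation}

We group the words into generations. The empty word is the \emph{root} of generation $0$. The \emph{block} of a root $u$ consists of $u$ and the words $uj^i$, where $j\in\{1,2,3\}$ and $1\le i<N(u,j)$. If $u$ is a root of generation $n$, then the words
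\begin{equation}\label{roots}
uj^ik\quad(1\le i<N(u,j),\ k\ne j)\qquad\text{and}\qquad uj^{N(u,j)}
\end{equation}
are roots of generation $n+1$. Every sufficiently long word extends exactly one root of generation $n$.

We will choose numbers $\varepsilon_n\le4^{-n}$ so that every root $u$ of generation $n$ satisfies
\begin{equation}\label{hyp}
\ar(u)\ge\varepsilon_n,\qquad|u|\le1/\varepsilon_n,\qquad\text{and all tips of $V_u$ have exponent at least }\varepsilon_n.
\end{equation}
For $n=0$ we take $\varepsilon_0=\min\{\ar(\emptyset),1/2\}$. Suppose that \eqref{hyp} holds for some $n$. Since $I\le|u|$, the numbers $N(u,j)$ are bounded by
\[
N_n=C_2/\varepsilon_n\quad\text{in case (S)},\qquad N_n=\exp(C_2/\varepsilon_n)\quad\text{in case (A)},
\]
for a universal $C_2\ge3$. With a small universal constant $c_0>0$, we set
\[
\eta_n=2^{-n-3},\qquad\beta_n=\eta_n/N_n,\qquad t_n=c_0\beta_n\eta_n\varepsilon_n/M\le4^{-n}.
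\]

All stars in the block of a root $u$ of generation $n$ have size $t=t_n$. To define their centers, let $o_u$ be the center of the smallest rectangle with sides parallel to the axes that contains $\Delta_u$. Every closed half-plane whose boundary passes through $o_u$ contains a side of this rectangle, and so it meets $\br\Delta_u$. Hence $o_u\in\br\Delta_u$. We define
\begin{align*}
c_u&=(1-\eta_n)o_u+\tfrac13\eta_n\big(p_1(u)+p_2(u)+p_3(u)\big),\\
c_w&=(1-2\beta_n)p_j(w)+\beta_np_k(w)+\beta_np_l(w)\qquad\text{for }w=uj^i,\ 1\le i<N(u,j).
\end{align*}
All barycentric coordinates of these centers are at least $\beta_n$.

We check that the stars exist. We claim that every word $w$ in the block satisfies
\begin{equation}\label{blockarea}
\ar(w)\ge c_0\eta_n\varepsilon_n.
\end{equation}
If this holds for $w$, then the heights of $\Delta_w$ are at least $2c_0\eta_n\varepsilon_n$, and therefore
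\begin{equation}\label{bary}
\text{on $\br B(c_w,Mt_n)$ each barycentric coordinate is within $\beta_n/2$ of that of $c_w$.}
\end{equation}
In particular this ball lies in $\Delta_w$, so the star at $w$ is defined. By (S2), the ball contains the three sets $X_j(wj)$.

The bound \eqref{blockarea} holds for $u$. Suppose that it holds for $u,uj,\dots,uj^{i-1}$, where $1\le i\le N(u,j)$. By \eqref{bary}, Lemma \ref{area} applies with $\mu=\eta_n/6$ at $u$, and with $\mu=1-3\beta_n$ at the other words. The product of the numbers $\lambda_j$ telescopes, and \eqref{tip} and \eqref{N} give
\begin{equation}\label{chain}
\ar(uj^i)\ge\frac{|F(h_{I+i+2})-F(0)|}{|F(h_{I+2})-F(0)|}\cdot\frac{\eta_n}6\,(1-3\beta_n)^{N_n}\varepsilon_n\gtrsim\eta_n\varepsilon_n.
\end{equation}
The implicit constant does not depend on $c_0$, so \eqref{blockarea} follows by induction if $c_0$ is small.

It remains to verify \eqref{hyp} for the roots \eqref{roots}. The estimate \eqref{chain} covers $uj^{N(u,j)}$. Lemma \ref{area} with $\mu=\beta_n/2$ gives $\ar(uj^ik)\gtrsim t_n$. The new tips have exponent at least $t_n/6$ by (S3), and the new roots have length at most $1/\varepsilon_n+N_n$. Thus \eqref{hyp} holds for $n+1$ with
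\[
\varepsilon_{n+1}=c\,4^{-n}\varepsilon_n/N_n,
\]
where $c>0$ is a small universal constant. This completes the definition of $f$ on every $\br W_w$.

In case (S) we have $\log(1/\varepsilon_{n+1})\le2\log(1/\varepsilon_n)+C(n+1)$. In case (A) we have $1/\varepsilon_{n+1}\le\exp(C/\varepsilon_n)$ with $C\ge 2$, so $y_n=2C/\varepsilon_n$ satisfies $y_{n+1}\le e^{y_n}$. Hence there is an integer $C_3$ such that
\begin{equation}\label{growth}
1/\varepsilon_n\le\exp(2^{n+C_3})\quad\text{in case (S)},\qquad1/\varepsilon_n\le T_{n+C_3}\quad\text{in case (A)}.
\end{equation}

\subsection{The size of the cells}
We first show that trimmed sides have very short images. Then we show that each generation halves the diameter of the cells.

\begin{lemma}\label{short}
Let $u$ be a root of generation $n$, and let $\sigma\subset\partial V_u$ be a side of a triangle $V_{uv}$. Then $\diam f(\sigma^\circ)\lesssim3^{-n}$.
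\end{lemma}

\begin{proof}
Let $\tau$ be the full side that contains $\sigma$. We identify the sides in $\tau$ with subintervals of $[0,1]$, and we write $|\cdot|$ for their length. Let $u_0,\dots,u_n=u$ be the roots that $u$ extends. Let $n_0$ be the first index for which $V_{u_{n_0}}$ has a side in $\tau$. For $n_0\le a\le n$, let $\sigma^a$ be the side of $V_{u_a}$ that contains $\sigma$. We claim that
\begin{equation}\label{quarter}
|\sigma^{a+1}|\le|\sigma^a|/4.
\end{equation}
In case (S) this holds because $|u_{a+1}|\ge|u_a|+2$. In case (A), suppose first that $u_{a+1}=u_aj^ik$. The denominators $r,r'$ of the endpoints then become $(i+1)r+r'$ and $ir+r'$, whose product is at least $(r+r')^2\ge4rr'$. Suppose next that $u_{a+1}=u_aj^N$, and write $u_a=vj^I$ as before. The side of $V_v$ that contains $\sigma$ has denominator $r$ at $q_j(v)$ and denominator $r'\le r$ at its other end, because either it is full or $q_j(v)$ is the most recent mediant. Therefore, by \eqref{N},
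\[
\frac{|\sigma^{a+1}|}{|\sigma^a|}=\frac{Ir+r'}{(I+N)r+r'}\le\frac{I+1}{I+N}\le\frac{2h_{I+N}}{h_I}\le2\kappa\le\frac14.
\]
This proves \eqref{quarter}.

If $\tau\subset\partial V$, then $n_0=0$ and $|\sigma|\le4^{-n}$. By \eqref{outer}, $\diam f(\sigma)\lesssim4^{-5n/6}\le3^{-n}$.

Otherwise $f(\tau)$ lies on a star of size $t=t_{n_0-1}\le4^{1-n_0}$. For a side $\rho\subset\tau$, let $d(\rho)$ be its distance from the nearer endpoint of $[0,1]$, let $\alpha$ be the exponent at that endpoint, and define
\[
\delta(\rho)=t\,|\rho|\max\{|\rho|,d(\rho)\}^{\alpha-1}\le t\,|\rho|^\alpha.
\]
If $\rho$ has no tip, then $d(\rho)\ge|\rho|$. If it has a tip, then $d(\rho)=0$ and $\rho^\circ$ has distance at least $|\rho|/4$ from $\{0,1\}$. In either case (S3) gives $\diam f(\rho^\circ)\lesssim\delta(\rho)$. Moreover, $\delta(\rho')\le\delta(\rho)$ when $\rho'\subset\rho$.

If $\sigma^a$ has no tip, then $\delta(\sigma^{a+1})\le\delta(\sigma^a)/4$ by \eqref{quarter}. If $\sigma^{a+1}$ has a tip, then this tip is at a vertex $q_j(u_a)$ and $u_{a+1}=u_aj^{N(u_a,j)}$, so $\delta(\sigma^{a+1})\le\kappa\,\delta(\sigma^a)$ by \eqref{N}. At most one index $a$ falls under neither case. Hence $\delta(\sigma)\le\delta(\sigma^n)\le4^{-(n-n_0-1)}t\lesssim4^{-n}$.
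\end{proof}

\begin{lemma}\label{halving}
If $u$ is a root of generation $n$, then $\diam Q_u\lesssim2^{-n}$.
\end{lemma}

\begin{proof}
In this proof we measure distances in the maximum norm of $\R^2$. Let $D_n$ be the largest diameter of a cell of a root of generation $n$. Fix such a root $u$, and let $\delta_n=C3^{-n}$ be the bound from Lemma \ref{short}.

Each vertex of $Q_u$ lies in some $X_j(u)$, and so it is within $\delta_n$ of $p_j(u)$. By the choice of $o_u$, every point of $\br Q_u$ is within $D_n/2+\delta_n$ of $o_u$.

By \eqref{bary}, the inner vertices of the star at any word $w$ of the block are within $\beta_nD_n$ of $c_w$. The center $c_u$ is within $\eta_nD_n$ of $o_u$. For $w=uj^i$ the center $c_w$ is within $2\beta_nD_n$ of $p_j(w)$, which is an inner vertex of the preceding star. Since $\beta_nN_n=\eta_n$, all inner vertices in the block are within $4\eta_nD_n$ of $o_u$. Consequently, the distance from such a vertex to any point of $\br Q_u$ is at most
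\[
D':=(1/2+4\eta_n)D_n+\delta_n.
\]

Now consider the cells of the roots \eqref{roots}. The vertices of $Q_{uj^ik}$ are among two inner vertices of the block and the points $p_l(uj^{i-1})$ and $p_l(uj^i)$. The last two lie in $X_l(uj^{i-1})$, so their distance is at most $\delta_n$ by Lemma \ref{short}.

Let $N=N(u,j)$. The cell $Q_{uj^N}$ is the convex hull of one inner vertex of the block and the images of the two sides of $V_{uj^N}$ that meet at $q_j(u)$. One of these sides has no tip, so its image has diameter at most $\delta_n$. The image of the other is the segment $F([0,h_{I+N}])$. Since $(h_{I+N}/h_{I+1})^\alpha\le2\kappa$, it is at most half as long as the segment $F([0,h_{I+1}])\subset\br Q_u$. So the union of the two images has diameter at most $D_n/2+\delta_n$.

In both cases the cell has diameter at most $D'$. Therefore
\[
2^{n+1}D_{n+1}\le(1+2^{-n})\,2^nD_n+C(2/3)^n,
\]
and the sequence $2^nD_n$ is bounded.
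\end{proof}

\subsection{Completion of the proof}
By the Schoenflies theorem, for each $m$ there is a homeomorphism $f_m$ of $\C$ that agrees with $f$ outside the triangles of level $m$ and maps each such triangle $V_w$ onto $Q_w$. By \eqref{hyp} and Lemma \ref{halving},
\begin{equation}\label{cells}
\diam Q_w\lesssim2^{-n}\qquad\text{whenever }|w|\ge1/\varepsilon_n.
\end{equation}
Hence $f_m$ converges uniformly to a continuous extension of $f$, and $f(\br V_w)\subset\br Q_w$ for every $w$.

The map $f$ is injective. Indeed, given two distinct points, assign to each one a closed triangle of level $m$ that contains it, or the point itself if there is no such triangle. For large $m$ the two sets are disjoint, and $f$ maps each of them into its image under $f_m$. Since $f$ is also proper, it is a homeomorphism of $\C$. It is conformal off $K_0$, and it is not affine because it maps $W$ onto a non-convex hexagon.

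If $x,y\in K_0$ and $|x-y|\le\exp(-C/\varepsilon_n)$, then by (G3) they lie in intersecting closed triangles of level $\lceil1/\varepsilon_n\rceil$, and \eqref{cells} gives $|f(x)-f(y)|\lesssim2^{-n}$. By \eqref{growth}, there is an integer $C_4$ with $\exp(-C/\varepsilon_n)\ge s_{n+C_4}$ for all $n$. Therefore
\[
|f(x)-f(y)|\lesssim\omega_K(|x-y|)\qquad\text{for }x,y\in K_0,\ 0<|x-y|<1/3.
\]

It remains to pass from $K_0$ to the plane. Let $x\notin K_0$ be at small distance $d$ from $K_0$, and let $x'\in K_0$ be a nearest point. Since $K_0$ is a continuum, Beurling's projection theorem \cite[Section III.9]{GM} shows that the harmonic measure of $\partial B(x',\sqrt d)$ at $x$, relative to $B(x',\sqrt d)\setminus K_0$, is at most $Cd^{1/4}$. The function $|f-f(x')|$ is bounded and subharmonic there, so
\[
|f(x)-f(x')|\lesssim\omega_K(\sqrt d)+d^{1/4}.
\]
Now let $x,y\in\C$, with $t=|x-y|$ small. If $\dist(x,K_0)\le\sqrt t$, then comparing $x$ and $y$ with their nearest points in $K_0$ gives
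\[
|f(x)-f(y)|\lesssim\omega_K(t^{1/5})+t^{1/8}\lesssim\omega_K(t).
\]
If $\dist(x,K_0)>\sqrt t$, then Cauchy's estimate and the boundedness of $f'$ near $\infty$ give $|f(x)-f(y)|\lesssim\sqrt t$. This completes the proof of Theorem \ref{main}(ii). \qed

\end{document}
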